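\documentclass[leqno,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\exc}{exc}
\newcommand{\brk}{\overline{\rk}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Rank and Nielsen equivalence in groups presented by large powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a finite presentation whose relators are powers, each at least one hundred times as long as the longest root.
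We prove that its generating set has minimal cardinality, and we describe all generating sets of that cardinality.
There is no restriction on the number of generators or relators.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{rank} $\rk(G)$ of a group $G$ is the least cardinality of a generating set.
Two tuples of elements of $G$ are \emph{Nielsen equivalent} if they differ by a sequence of \emph{Nielsen moves}: permuting the entries, inverting an entry, or multiplying an entry by another one.
Computing the rank is hard even in negative curvature. Indeed, no algorithm does so for all small cancellation groups \cite{BMS}.
The Nielsen classes of minimal generating tuples are known for some special families, such as two-generator one-relator groups with torsion \cite{Pri} and generic one-relator groups \cite{KS2}.

This article deals with presentations $\langle x_1,\dots,x_m\mid u_1^{n_1},\dots,u_k^{n_k}\rangle$ with large exponents, for which one expects the rank to be $m$.
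Two kinds of methods are available.
The first kind is homological.
The abelianization gives the answer if the exponents have a common prime factor, and Fox calculus refines this argument \cite{LM}.
If each $u_i$ has order $n_i$, the first $\ell^2$-Betti number shows that the rank is at least $m-\sum 1/n_i$, see \cite{PT}.
This bound is void when there are many relators.

The second kind is geometric, and relies on moves on labelled graphs due to Arzhantseva and Ol'shanski\u\i\ \cite{AO}.
It needs exponents that are large \emph{compared with the number of generators}.
In this way Kapovich and Schupp studied subgroups of bounded rank in Coxeter groups, Artin groups and one-relator groups with torsion \cite{KS1}.
Carette and Weidmann proved that a Coxeter group on $m$ generators has rank $m$ if all its labels are at least $6\cdot 2^m$ \cite{CW}.
There the dependence on $m$ cannot be removed: Weidmann found Coxeter groups of rank less than $m$ whose labels are all at least $2^{m-2}$, see \cite[Section~3]{CW}.

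This leaves the following problem.
If \emph{all} relators are large powers, can one determine the rank and the minimal generating tuples under a hypothesis that involves neither $m$, nor $k$, nor the arithmetic of the exponents?
We show that one can.

\subsection{Groups presented by large powers}
\label{sec: setting}

Let $F$ be the free group on a finite set $X$ of cardinality $m\geq 2$.
Let $U$ be a finite non-empty set of non-trivial cyclically reduced words, called the \emph{roots}.
We assume that no root is a proper power, and that no root is conjugate to another root or to its inverse.
Given positive integers $(n_u)_{u\in U}$, we let
\[
G=\langle X\mid u^{n_u},\ u\in U\rangle
\qquad\text{and}\qquad
\ell=\max_{u\in U}|u|.
\]
Our only hypothesis is
\begin{equation}
\label{eq: star}
n_u|u|\geq 100\,\ell,\quad\text{for every } u\in U.
\tag{$\star$}
\end{equation}
For roots of equal length, it says that the exponents are at least $100$.

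A \emph{power move} on a tuple replaces an entry $g$ of finite order by another generator of the cyclic group $\langle g\rangle$.
An element of a free group is \emph{primitive} if it belongs to a basis.

\begin{thm}
\label{T: main}
If \eqref{eq: star} holds, then $G$ has rank $m$, and every generating $m$-tuple of $G$ is obtained from $X$ by Nielsen moves and power moves.
If in addition no root is primitive in $F$, then every generating $m$-tuple of $G$ is Nielsen equivalent to $X$.
\end{thm}

To our knowledge, even the statement about the rank is new.

\begin{ex}
For every $m\geq 3$ the group
\[
\langle x_1,\dots,x_m\mid x_i^{201},\ (x_ix_j)^{100},\ i<j\rangle
\]
has rank $m$.
It is perfect, and $\sum 1/n_u>m$ as soon as $m\geq 201$.
Weidmann's examples show that the analogous statement fails for generators of order two, however large the other exponents are.
\end{ex}

The hypothesis is optimal up to the value of the constant.

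\begin{ex}
Let $n\geq 2$ and consider
\[
\langle x,y\mid x^{2n},\ (x^ny)^{2n},\ (x^{-n}y)^{2n+1}\rangle .
\]
In this group $x^ny=x^{-n}y$, and the order of this element divides two coprime integers.
Hence the group is cyclic.
Here $\ell=n+1$ and the shortest relator has length $2n$.
Thus $100$ cannot be replaced in \eqref{eq: star} by a constant smaller than $2$, and no lower bound on the exponents alone is sufficient.
\end{ex}

The last part of Theorem~\ref{T: main} has the following consequence for isomorphisms.
For two generators and one relator it is due to Pride \cite{Pri}.

\begin{cor}
\label{C: lifting}
Assume that \eqref{eq: star} holds and that no root is primitive.
For every normal subgroup $N'$ of $F$, every isomorphism $F/N'\to G$ is induced by an automorphism of $F$.
In particular, every automorphism of $G$ lifts to an automorphism of $F$.
\end{cor}

The method also applies to subgroups.
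As in \cite{DV}, a finitely generated subgroup $K$ of a group is \emph{compressed} if every subgroup containing $K$ has rank at least $\rk(K)$.
For instance, retracts of $G$ are compressed and finitely presented.

\begin{thm}
\label{T: subgroups}
Assume that \eqref{eq: star} holds, and let $K$ be a subgroup of $G$.
\begin{enumerate}
\item If $K$ is a proper subgroup of finite index, then $\rk(K)>m$.
\item If $K$ is compressed and finitely presented, then it has a finite presentation on $\rk(K)$ generators in which every relator is a proper power.
\item If $K$ is compressed and torsion-free, then it is free.
\end{enumerate}
\end{thm}

\subsection{Periodic paths in Stallings graphs}

Our main tool is an estimate in the free group.
A \emph{run} is a path in a labelled graph that reads a subword of a power of a root or of its inverse.
Informally, a family of runs is \emph{simple} if it never crosses an edge twice at the same position of the same root.

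\begin{thm}[see Theorem~\ref{T: runs}]
\label{T: runs intro}
Let $\Gamma$ be a folded graph representing a compressed subgroup of $F$.
If $\sigma_1,\dots,\sigma_q$ is a simple family of runs in $\Gamma$, then the number of distinct edges that they cross is at least
\[
|\sigma_1|+\dots+|\sigma_q|-6\ell q .
\]
\end{thm}

Thus long runs are almost disjoint on average, whatever the rank of $\Gamma$.
The closest results that we know are the $w$-cycles theorem \cite{HW,LW1} and the dependence theorem of Louder and Wilton \cite{LW2}.
They concern closed paths reading powers of a single word.
Here the paths need not be closed and the number of words is arbitrary.
We derive the estimate from a theorem of Jaikin-Zapirain \cite{Jai}, by which compressed subgroups of free groups are strongly inert.

\subsection{Strategy of the proof}

Represent a minimal generating tuple of $G$ by a folded graph $\Gamma$.
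If a path of $\Gamma$ reads a relator with one letter missing, we may add an edge to close it up.
We may then delete any edge that the new cycle crosses exactly once.
This is a form of the Arzhantseva--Ol'shanski\u\i\ move.
The usual argument finds on such a path a long arc with no branch point, and deletes it to shorten the graph.
This is where the exponents must be large compared with the rank, since otherwise every vertex could be a branch point.

We keep all the edges instead, and go on adding new ones as long as the graph stays folded.
The crucial fact is that the cycles created in this way remain almost disjoint (Proposition~\ref{P: thin}).
The proof is by induction.
If the cycles are almost disjoint, one can delete an edge from each of them while breaking the other cycles in very few places.
The resulting graph represents a compressed subgroup of $F$, because the tuple is minimal.
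So Theorem~\ref{T: runs intro} applies to the pieces, and controls the next cycle as well.

When a new edge finally creates a fold, we have enough freedom to delete one edge from each cycle while keeping the two edges to be folded.
Folding them decreases the number of vertices, and we start again.
For a suitable initial graph, the process ends at the rose with $m$ petals.

\subsection{Burnside groups}

It is an open question whether the free Burnside groups $B(m,n)$ of large exponent are Hopfian, see \cite{CS}.
We do not settle it.
Nielsen moves and power moves send free generating tuples of $B(m,n)$ to free generating tuples.
Hence Theorem~\ref{T: main} shows, for all $m\geq 2$ and $n\geq 100$, that an endomorphism of $B(m,n)$ is an automorphism whenever its surjectivity follows from the relations $u^n=1$ with $|u|\leq n/100$.
For longer roots our induction breaks down, because the edges deleted from short cycles may cut a long cycle into pieces shorter than its root.

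\section{Free groups and graphs}

From now on $F$, $U$, $G$ and $\ell$ are as in Section~\ref{sec: setting}, and \eqref{eq: star} holds.
General references for this section are \cite{LS,Sta}.

\subsection{Periods}

A \emph{period} is a cyclic permutation $a$ of a root $u$ or of its inverse.
We then write $n_a=n_u$, and we denote by $a^\infty$ the infinite word $aaa\cdots$.
A period is not a proper power. It is not a cyclic permutation of its own inverse either, since no non-trivial element of $F$ is conjugate to its inverse.

\begin{lem}
\label{L: overlap}
If $a$ and $b$ are distinct periods, then every common prefix of $a^\infty$ and $b^\infty$ has length less than $2\ell$.
\end{lem}

\begin{proof}
If there is a common prefix of length $|a|+|b|$, then $a$ and $b$ are powers of the same word \cite{FW}.
Neither is a proper power, so $a=b$.
\end{proof}

\begin{lem}
\label{L: order}
If $a$ is a period and $d<n_a$ is a positive divisor of $n_a$, then $a^d\neq 1$ in $G$.
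\end{lem}

\begin{proof}
By Lemma~\ref{L: overlap} and \eqref{eq: star}, the presentation satisfies $C'(1/6)$.
Suppose that $a^d=1$.
By Greendlinger's lemma \cite[Theorem~V.4.4]{LS}, the word $a^d$ contains more than half of $b^{n_b}$ for some period $b$.
By Lemma~\ref{L: overlap}, $b$ is a cyclic permutation of $a$.
This contradicts $d\leq n_a/2$.
\end{proof}

\subsection{Graphs}

Unless stated otherwise, a \emph{graph} is finite and connected, has a base vertex, and has oriented edges labelled by $X$.
Morphisms preserve base vertices, orientations and labels.
A path is a sequence of \emph{steps}.
Each step crosses an edge forwards or backwards, and reads its label or the inverse of its label accordingly.
Reading labels defines a homomorphism $\pi_1(\Gamma)\to F$, whose image we denote by $H(\Gamma)$.

A graph is \emph{folded} if two distinct edges with the same label never have the same initial vertex, nor the same terminal vertex.
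In this case $\pi_1(\Gamma)\to F$ is injective, and we identify $\pi_1(\Gamma)$ with $H(\Gamma)$.
Moreover $\Gamma$ is a subgraph of the Schreier graph of $H(\Gamma)\backslash F$.
Any graph can be made folded by a sequence of Stallings folds.
Folds are $\pi_1$-surjective and do not change $H(\Gamma)$.

\subsection{Compressed subgroups}

For a free group $J$ of finite rank, let $\brk(J)=\max\{\rk(J)-1,0\}$.
We use the following two results.

\begin{thm}[Jaikin-Zapirain {\cite[Corollary~1.2 and Section~2.8]{Jai}}]
\label{T: inertia}
Let $H$ be a compressed subgroup of $F$.
Then $H$ is strongly inert. That is, for every finitely generated subgroup $J$ of $F$,
\[
\sum_{HgJ\in H\backslash F/J}\brk\left(J\cap g^{-1}Hg\right)\leq \brk(J).
\]
\end{thm}

More precisely, it is proved in \cite{Jai} that compressed subgroups are $L^2$-independent.
The passage from $L^2$-independence to inertia goes back to \cite{AJ}.

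\begin{thm}[Baumslag--Steinberg \cite{BS}]
\label{T: BS}
Let $H$ be a subgroup of $F$ of finite rank $r$.
Let $w\in H$ be neither primitive nor a proper power in $H$.
If $w=z^j$ with $z\in F$ and $j\geq 2$, then $\rk\langle H,z\rangle\leq r-1$.
\end{thm}

\section{Runs}

\subsection{Germs and lines}

\begin{df}
A \emph{run} is a non-empty path $\sigma$ together with a period $a$ such that the label of $\sigma$ is a prefix of $a^\infty$.

Consider a step of $\sigma$ that crosses an edge $e$ labelled $x$.
Let $b$ be the cyclic permutation of $a$ that starts at this step.
If $e$ is crossed forwards, the \emph{germ} of the step is $(e,b)$.
Otherwise $b=x^{-1}c$ for some word $c$, and the germ is $(e,xc^{-1})$.

A family of runs is \emph{simple} if the germs of all the steps of all its members are pairwise distinct.
\end{df}

In both cases the germ records the period that is read when the run is oriented so as to cross $e$ forwards.

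Assume that the graph is folded.
Then a run extends uniquely to a maximal path, possibly infinite, that continues to read the same periodic word in both directions.
We call this path its \emph{line}.
Up to reversal and a shift of the indices, a line is determined by any one of its germs.

Suppose that two steps of a line have the same germ.
They cross the same edge in the same direction, as $a$ is not a cyclic permutation of $a^{-1}$.
Their distance along the line is a multiple of $|a|$, as $a$ is not a proper power.
Hence the line winds indefinitely around a closed path labelled $a^d$.
We then say that the line is \emph{closed}, and the least such $d\geq 1$ is its \emph{degree}.
A \emph{turn} is a subpath of length $d|a|$.
It is a closed run that contains each germ of the line exactly once.

\subsection{The excess of a family of runs}

Let $\cS$ be a finite family of paths, and let $|\cS|$ be the number of its members.
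For an edge $e$, we write $\mu_\cS(e)$ for the total number of steps of these paths that cross $e$, in either direction.
Let $E(\cS)$ be the set of edges with $\mu_\cS(e)\geq 1$.
The \emph{excess} of $\cS$ is
\[
\exc(\cS)=\sum_{\sigma\in\cS}|\sigma|-|E(\cS)|=\sum_{e\in E(\cS)}\left(\mu_\cS(e)-1\right).
\]
Since $\mu\leq 2(\mu-1)$ whenever $\mu\geq 2$, we have
\begin{equation}
\label{eq: shared}
\sum_{e\,:\,\mu_\cS(e)\geq 2}\mu_\cS(e)\leq 2\exc(\cS).
\end{equation}

\begin{thm}
\label{T: runs}
Let $\Gamma$ be a folded graph such that $H=H(\Gamma)$ is compressed in $F$.
Every simple family $\cS$ of runs in $\Gamma$ satisfies $\exc(\cS)\leq 6\ell|\cS|$.
\end{thm}

\begin{proof}
For a period $b$, let $t_b$ be the least integer such that $t_b|b|\geq 4\ell$.
It depends only on $|b|$, and $t_b|b|<5\ell$.
For $x\in X$, let $P_x$ be the set of periods that begin with $x$ and occur in a germ of $\cS$.
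At most $\ell$ periods occur in the germs of one run, so
\begin{equation}
\label{eq: number of periods}
\sum_{x\in X}|P_x|\leq \ell|\cS|.
\end{equation}

\begin{lem}
The elements $b^{t_b}$, for $b\in P_x$, freely generate a subgroup $J_x$ of $F$.
\end{lem}

\begin{proof}
A cyclically reduced word that begins with $x$ does not end with $x^{-1}$.
Hence the periods $b^{\pm1}$, for $b\in P_x$, are pairwise distinct.
Consider a non-empty reduced product of the elements $b^{\pm t_b}$.
By Lemma~\ref{L: overlap}, fewer than $2\ell$ letters of a factor cancel against each adjacent factor.
Every factor has length at least $4\ell$.
Thus a letter of each factor survives, and the product is non-trivial.
\end{proof}

We now build a finite, possibly disconnected, subgraph $\Delta_x$ of the Schreier graph of $J_x$ acting on $H\backslash F$, with respect to this basis.
Its vertices are the initial vertices $o(e)$ of the edges $e\in E(\cS)$ labelled $x$.
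As $\Gamma$ is folded, distinct such edges give distinct cosets.
Therefore
\begin{equation}
\label{eq: vertices}
\sum_{x\in X}|V(\Delta_x)|=|E(\cS)|.
\end{equation}

Let $\sigma\in\cS$ have period $a$, and consider two steps of $\sigma$ at distance $t_a|a|$ from each other.
They read the same letter $x^{\pm1}$.
Their germs have the form $(e,b)$ and $(e',b)$, for a common $b\in P_x$.
Orient $\sigma$ so that both steps are forwards, and choose the notation so that $(e,b)$ comes first.
Then $o(e)\,b^{t_b}=o(e')$.
We put in $\Delta_x$ the corresponding edge of the Schreier graph.
This edge determines the germ $(e,b)$.
As $\cS$ is simple, it also determines the pair of steps.
Consequently
\begin{equation}
\label{eq: edges}
\sum_{x\in X}|E(\Delta_x)|\geq\sum_{\sigma\in\cS}\left(|\sigma|-5\ell\right).
\end{equation}

The components of the Schreier graph of $J_x$ correspond to the double cosets $HgJ_x$, and their fundamental groups are the groups $J_x\cap g^{-1}Hg$.
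In a finite subgraph of such a component, the number of edges minus the number of vertices is at most $\brk(J_x\cap g^{-1}Hg)$.
So Theorem~\ref{T: inertia} gives
\[
|E(\Delta_x)|-|V(\Delta_x)|\leq\brk(J_x)\leq |P_x|.
\]
Summing over $x$ and using \eqref{eq: number of periods}, \eqref{eq: vertices} and \eqref{eq: edges}, we get $\exc(\cS)-5\ell|\cS|\leq\ell|\cS|$.
\end{proof}

\section{Relator cycles and cuts}

\subsection{Cuts}

A \emph{relator cycle} is a closed path labelled $a^{n_a}$, for some period $a$.
We view it as a run with period $a$.
By \eqref{eq: star}, its length is at least $100\ell$.
Changing its starting point does not affect its germs.

\begin{df}
Let $\cC$ be a finite family of relator cycles in a graph $\Omega$.
A \emph{cut} of $\cC$ is an enumeration $C_1,\dots,C_k$ of $\cC$ together with edges $e_1,\dots,e_k$ such that $C_i$ crosses $e_i$ exactly once, and does not cross $e_j$ for $j>i$.
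Let $\Gamma$ be obtained from $\Omega$ by deleting $e_1,\dots,e_k$ and keeping all the vertices.
We say that $\Omega$ is \emph{deduced from $\Gamma$ along $\cC$}.
\end{df}

Let $\Omega_\cC$ be the complex obtained from $\Omega$ by attaching a $2$-cell along each member of $\cC$.
Reading labels defines a homomorphism $\pi_1(\Omega_\cC)\to G$.
Given a cut, we can collapse the cells through $e_k,\dots,e_1$ in turn.
Hence $\Gamma$ is a deformation retract of $\Omega_\cC$, and in particular it is connected.
This proves the next lemma.

\begin{lem}
\label{L: two cuts}
If $\Omega$ is deduced along $\cC$ from both $\Gamma$ and $\Gamma'$, then the inclusions induce isomorphisms $\pi_1(\Gamma)\cong\pi_1(\Omega_\cC)\cong\pi_1(\Gamma')$ that commute with the maps to $G$. \qed
\end{lem}

We will construct cuts starting from the end.
Let $\cP\subset\cC$ be the family of cycles that are not yet numbered.
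Any edge $e$ with $\mu_\cP(e)=1$, together with the cycle of $\cP$ that crosses it, may receive the last available index.

\begin{lem}
\label{L: flexible}
Let $\cC$ be a finite family of relator cycles in a graph, and let $\cD$ be a family consisting of at most one path.
Assume that $\exc(\cP\cup\cD)\leq 7\ell(|\cP|+1)$ for every $\cP\subset\cC$.
Then for any edges $e$ and $f$, there is a cut of $\cC$ none of whose edges belongs to $E(\cD)\cup\{e,f\}$.
\end{lem}

\begin{proof}
Let $\cP\subset\cC$ be non-empty.
By \eqref{eq: shared}, at most $28\ell|\cP|$ steps of $\cP$ cross an edge on which $\mu_{\cP\cup\cD}\geq 2$.
Hence at least $72\ell|\cP|$ edges are crossed exactly once by $\cP$ and are not crossed by $\cD$.
One of them differs from $e$ and $f$.
So the construction above can be continued until every cycle is numbered.
\end{proof}

\subsection{Carriers}

Until the end of Section~\ref{sec: saturation}, we fix a compressed subgroup $K$ of $G$, of rank $r$.

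\begin{df}
A \emph{carrier} is a folded graph $\Gamma$ such that $H(\Gamma)$ has rank $r$ and has image $K$ in $G$.
The bases of $H(\Gamma)$ map to a single Nielsen class of generating $r$-tuples of $K$, which we denote by $[\Gamma]$.
\end{df}

If $\Gamma$ is a carrier, then $H(\Gamma)$ is compressed in $F$.
Indeed, a subgroup of $F$ containing $H(\Gamma)$ maps onto a subgroup of $G$ containing $K$, so its rank is at least $r$.

\begin{rem}
\label{R: folding}
Let $\Gamma_1$ be a graph such that $\pi_1(\Gamma_1)$ has rank $r$ and has image $K$ in $G$.
Let $\Gamma'$ be the folded graph obtained from it.
The surjection $\pi_1(\Gamma_1)\to\pi_1(\Gamma')$ cannot decrease the rank, because $\rk(K)=r$.
Free groups of finite rank are Hopfian, so it is an isomorphism.
In particular, $\Gamma'$ is a carrier.
\end{rem}

The next proposition extends Theorem~\ref{T: runs} to graphs deduced from a carrier.
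The subgroups of $F$ that such graphs represent need not be compressed.

\begin{prop}
\label{P: thin}
Let $\Omega$ be a folded graph deduced from a carrier along a family $\cC$.
Then $\cC$ is simple.
Moreover, if $\cR$ is a simple family of runs in $\Omega$ that contains $\cC$, then
\[
\exc(\cS)\leq 7\ell|\cS|,\quad\text{for every }\cS\subset\cR.
\]
\end{prop}

\begin{proof}
Let $C_1,\dots,C_k$ and $e_1,\dots,e_k$ be the given cut.
Each $C_i$ winds around a closed line and crosses some edge exactly once, so it is a turn of this line.
If two of the cycles had a common germ, they would be turns of the same line and would cross the same edges.
The definition of a cut excludes this.
Hence $\cC$ is simple.

We prove the inequality by induction on $k$.
For $k=0$ it follows from Theorem~\ref{T: runs}.
Assume that $k\geq 1$.

\smallskip
\noindent\textbf{Subfamilies of $\cC$.}
The graph $\Omega\setminus e_k$ is deduced from the carrier along $C_1,\dots,C_{k-1}$.
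Removing from $C_k$ the step across $e_k$ leaves a run $\gamma$ in this graph.
We apply the induction hypothesis to the simple family $\{C_1,\dots,C_{k-1},\gamma\}$.
As $\mu_\cC(e_k)=1$, replacing $\gamma$ by $C_k$ does not change the excess of a subfamily.
Thus
\begin{equation}
\label{eq: cycles}
\exc(\cP)\leq 7\ell|\cP|,\quad\text{for every }\cP\subset\cC.
\end{equation}

Suppose now that $\exc(\cS)>7\ell|\cS|$ for some $\cS\subset\cR$.
We choose such an $\cS$ that is maximal for inclusion, and we let $\cC_0=\cC\cap\cS$.
We are going to build a new cut of $\cC$ that breaks $\cS$ into few pieces.

\smallskip
\noindent\textbf{Cycles outside $\cS$.}
Let $\cP\subset\cC\setminus\cC_0$ be non-empty.
By maximality of $\cS$,
\[
\sum_{C\in\cP}|C|-|E(\cP)\setminus E(\cS)|=\exc(\cS\cup\cP)-\exc(\cS)<7\ell|\cP|.
\]
If $\cP$ crossed each edge of $E(\cP)\setminus E(\cS)$ at least twice, the left-hand side would be at least $50\ell|\cP|$.
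So some edge outside $E(\cS)$ is crossed exactly once by $\cP$.
It is then crossed exactly once by $\cP\cup\cC_0$.
Applying this repeatedly, we give the last indices of the new cut to the cycles of $\cC\setminus\cC_0$, using only edges outside $E(\cS)$.

\smallskip
\noindent\textbf{Cycles in $\cS$.}
Let $\cP\subset\cC_0$ be non-empty.
By \eqref{eq: shared} and \eqref{eq: cycles}, some $C\in\cP$ has at most $14\ell$ steps across edges on which $\mu_\cP\geq 2$.
Hence $C$ crosses a set $E_C$ of at least $86\ell$ edges on which $\mu_\cP=1$.
We start with $\cP=\cC_0$, remove $C$, and repeat.
This produces pairwise disjoint sets $E_C\subset E(\cS)$, for $C\in\cC_0$.
Any choice of edges $e_C\in E_C$ completes the cut.

We choose $e_C$ so as to minimize $\mu_\cS$ on $E_C$, and we let
\[
s=\sum_{C\in\cC_0}\left(\mu_\cS(e_C)-1\right).
\]
Each term is at most the average of $\mu_\cS-1$ over $E_C$.
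Since the sets $E_C$ are disjoint,
\begin{equation}
\label{eq: damage}
s\leq\frac{\exc(\cS)}{86\ell}.
\end{equation}

\smallskip
\noindent\textbf{Conclusion.}
Let $\Gamma'$ be the subgraph of $\Omega$ given by the new cut.
By Lemma~\ref{L: two cuts} it is a carrier.
Remove from the members of $\cS$ all the steps that cross an edge of this cut.
There are $|\cC_0|+s$ such steps.
A member of $\cC_0$ is closed and loses $j\geq 1$ steps, so what remains of it forms at most $j$ runs.
Any other member that loses $j\geq 0$ steps leaves at most $j+1$ runs.
We obtain a simple family $\cS'$ of runs in $\Gamma'$ with
\[
|\cS'|\leq|\cS|+s\qquad\text{and}\qquad\exc(\cS')=\exc(\cS)-s .
\]
By Theorem~\ref{T: runs} and \eqref{eq: damage},
\[
\exc(\cS)\leq 6\ell|\cS|+(6\ell+1)s\leq 6\ell|\cS|+\frac{7}{86}\exc(\cS).
\]
Hence $\exc(\cS)\leq\frac{516}{79}\ell|\cS|\leq 7\ell|\cS|$, which contradicts the choice of $\cS$.
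\end{proof}

\section{Saturation}
\label{sec: saturation}

\subsection{Saturated graphs}

\begin{df}
A folded graph $\Theta$ is \emph{saturated} if, for every period $a$, every path labelled by $a^{n_a}$ with its last letter removed extends to a relator cycle.
We denote by $\Theta^*$ the complex obtained from $\Theta$ by attaching a $2$-cell along every relator cycle.
\end{df}

Since a saturated graph is folded, each of its paths labelled $a^{n_a}$ is closed.

\begin{df}
A graph $\Gamma'$ \emph{dominates} a graph $\Gamma$ if the following holds.
For every morphism from $\Gamma'$ to a saturated graph $\Theta$, there is a morphism $\Gamma\to\Theta$ such that $\pi_1(\Gamma)$ and $\pi_1(\Gamma')$ have the same image in $\pi_1(\Theta^*)$.
\end{df}

This relation is transitive.
A graph obtained from $\Gamma$ by folds dominates $\Gamma$.

\begin{lem}
\label{L: domination}
If $\Omega$ is deduced along $\cC$ from both $\Gamma$ and $\Gamma'$, then $\Gamma'$ dominates $\Gamma$.
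\end{lem}

\begin{proof}
Let $C_1,\dots,C_k$ and $e_1,\dots,e_k$ be the cut that defines $\Gamma'$.
We extend a morphism $\Gamma'\to\Theta$ over $e_1,\dots,e_k$ in turn.
When we reach $e_i$, the morphism is already defined on the rest of $C_i$, and saturation provides an image for $e_i$.
The resulting morphism $\Omega\to\Theta$ sends relator cycles to relator cycles.
Hence it extends to a map $\Omega_\cC\to\Theta^*$.
By Lemma~\ref{L: two cuts}, its restriction to $\Gamma$ has the required property.
\end{proof}

\subsection{The induction step}

The following notion keeps track of power moves.
A carrier $\Gamma$ is \emph{marked} if it contains a closed path that is labelled by a positive power of a period and represents a primitive conjugacy class of $\pi_1(\Gamma)$.
Primitive elements are not proper powers, so such a path is a turn of a closed line.

\begin{prop}
\label{P: step}
Let $\Gamma$ be a carrier from which no saturated graph can be deduced.
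Then $\Gamma$ is dominated by a carrier $\Gamma'$ with fewer vertices, for which one of the following holds.
\begin{enumerate}
\item The carrier $\Gamma'$ is marked, and a tuple in $[\Gamma']$ is obtained from a tuple in $[\Gamma]$ by a power move.
\item We have $[\Gamma']=[\Gamma]$, and $\Gamma'$ is marked if $\Gamma$ is.
\end{enumerate}
\end{prop}

\begin{proof}
A folded graph with the same vertices as $\Gamma$ has at most $m|V(\Gamma)|$ edges.
So we can choose a folded graph $\Omega$, deduced from $\Gamma$ along a family $\cC$, with as many edges as possible.
By assumption $\Omega$ is not saturated.
Thus there are a period $a$ and a path $\gamma$ in $\Omega$, labelled by $a^{n_a}$ without its last letter, that does not extend to a relator cycle.
We write $n=n_a$ and denote by $p$ the initial vertex of $\gamma$.

\smallskip
\noindent\textbf{Case 1: the line of $\gamma$ is closed.}
Let $d$ be its degree, and let $D$ be the turn labelled $a^d$ that starts at $p$.
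By the choice of $\gamma$, the integer $d$ does not divide $n$.
In particular no member of $\cC$ is a turn of this line, so $\cC\cup\{D\}$ is simple.
By Proposition~\ref{P: thin} and Lemma~\ref{L: flexible}, there is a cut of $\cC$ that avoids $D$.
It defines a carrier $\Gamma_1$ that contains $D$, dominates $\Gamma$, and satisfies $[\Gamma_1]=[\Gamma]$.

Let $w$ be the label of a path in $\Gamma_1$ from the base vertex to $p$.
Put $v=waw^{-1}$ and $H=H(\Gamma_1)$.
By definition of the degree, $H\cap\langle v\rangle=\langle v^d\rangle$.
Every root of $v^d$ in $F$ lies in $\langle v\rangle$, so $v^d$ is not a proper power in $H$.

Let $c=\gcd(d,n)$, which is a proper divisor of $d$.
The vertices $p$ and $p\,a^c$ of $D$ are distinct.
Identify them and fold, and call the result $\Gamma'$.
This graph has fewer vertices than $\Gamma$, and $H(\Gamma')=\langle H,v^c\rangle$.
As $v^n=1$ in $G$, the elements $v^c$ and $v^d$ generate the same finite cyclic subgroup of $G$.
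Hence $H(\Gamma')$ has image $K$ in $G$, and its rank is at least $r$.

Theorem~\ref{T: BS} now shows that $H$ has a basis of the form $(v^d,h_2,\dots,h_r)$.
The tuple $(v^c,h_2,\dots,h_r)$ generates $H(\Gamma')$, so it is a basis of this group.
Thus $\Gamma'$ is a marked carrier, and the images in $G$ of these two bases differ by a power move.

It remains to check that $\Gamma'$ dominates $\Gamma_1$.
Given a morphism from $\Gamma'$ to a saturated graph $\Theta$, we compose it with $\Gamma_1\to\Gamma'$.
The image $z$ of $v^c$ in $\pi_1(\Theta^*)$ satisfies $z^{n/c}=1$, and $z^{d/c}$ lies in the image of $H$.
Since $n/c$ and $d/c$ are coprime, $z$ lies in the image of $H$ too.
Therefore (1) holds.

\smallskip
\noindent\textbf{Case 2: the line of $\gamma$ is not closed.}
Then the germs of $\gamma$ are pairwise distinct, and none of them lies on a closed line.
If $\Gamma$ is marked, let $\cD$ consist of a turn $D$ that witnesses this.
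Otherwise let $\cD$ be empty.
The turn $D$ lies in $\Gamma$, whereas each member of $\cC$ crosses an edge outside $\Gamma$.
So $D$ has no germ in common with a member of $\cC$.
It follows that the family $\cC\cup\{\gamma\}\cup\cD$ is simple, and Proposition~\ref{P: thin} applies to it.

Add to $\Omega$ a new edge $e$ that completes $\gamma$ to a relator cycle $C$.
The resulting graph $\Omega^+$ is deduced from $\Gamma$ along $\cC^+=\cC\cup\{C\}$.
By the choice of $\Omega$, it is not folded.
Hence some edge $f$ of $\Omega$ has the same label as $e$, and has the same initial vertex or the same terminal vertex.
It does not have both, for otherwise it would complete $\gamma$ in $\Omega$.

Replacing $\gamma$ by $C$ does not change the excess of any subfamily.
By Lemma~\ref{L: flexible}, there is a cut of $\cC^+$ that avoids $E(\cD)\cup\{e,f\}$.
Let $\Gamma_1\subset\Omega^+$ be the graph that it defines, and let $\Gamma'$ be the folded graph obtained from $\Gamma_1$.
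Folding $e$ with $f$ identifies two distinct vertices, so $\Gamma'$ has fewer vertices than $\Gamma$.
By Lemma~\ref{L: domination}, $\Gamma'$ dominates $\Gamma$.
By Lemma~\ref{L: two cuts} and Remark~\ref{R: folding}, $\Gamma'$ is a carrier, and there are isomorphisms
\[
\pi_1(\Gamma)\cong\pi_1(\Omega^+_{\cC^+})\cong\pi_1(\Gamma_1)\cong\pi_1(\Gamma')
\]
that commute with the maps to $G$.
Hence $[\Gamma']=[\Gamma]$.
If $\Gamma$ is marked, then $D$ lies in both $\Gamma$ and $\Gamma_1$.
So its image in $\Gamma'$ represents a primitive conjugacy class, and (2) holds.
\end{proof}

\subsection{Realizing finitely many relations}

\begin{prop}
\label{P: saturation}
Let $y=(y_1,\dots,y_r)$ be a tuple of elements of $F$ whose image $\bar y$ in $G$ generates $K$.
Let $R\subset F$ be a finite set of conjugates of the relators $u^{n_u}$.
There are a carrier $\Gamma$ and a saturated graph $\Omega$ deduced from $\Gamma$ with the following properties.
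\begin{enumerate}
\item The group $H(\Omega)$ contains $y_1,\dots,y_r$ and $R$, and has image $K$ in $G$.
\item The quotient $\pi_1(\Omega^*)$ of $H(\Omega)$ is generated by the images of $y_1,\dots,y_r$, and the elements of $R$ are trivial in it.
\item The tuples in $[\Gamma]$ are obtained from $\bar y$ by Nielsen moves and power moves. If $\Gamma$ is not marked, then $\bar y\in[\Gamma]$.
\end{enumerate}
\end{prop}

\begin{proof}
Take a wedge of $r$ circles labelled $y_1,\dots,y_r$.
For each element $wu^{n_u}w^{-1}$ of $R$, attach at the base vertex a segment labelled $wu^{n_u}$, leaving its other end free.
By Remark~\ref{R: folding}, folding this graph gives a carrier $\Gamma_0$ with $\bar y\in[\Gamma_0]$.

We apply Proposition~\ref{P: step} repeatedly.
The number of vertices decreases, so we reach a carrier $\Gamma$ that dominates $\Gamma_0$ and from which a saturated graph $\Omega$ is deduced.
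Once a power move has occurred, all the subsequent carriers are marked.
This proves (3).

Domination, applied to the inclusion $\Gamma\to\Omega$, yields a morphism $\Gamma_0\to\Omega$.
In particular each $y_i$ belongs to $H(\Omega)$.
On the image of each attached segment, the part labelled $u^{n_u}$ is closed, since $\Omega$ is saturated.
So the elements of $R$ belong to $H(\Omega)$ and are trivial in $\pi_1(\Omega^*)$.
Finally, $\pi_1(\Gamma)$ maps onto $\pi_1(\Omega^*)$ by Lemma~\ref{L: two cuts}.
Hence $H(\Omega)$ has image $K$ in $G$, and by domination $\pi_1(\Gamma_0)$ maps onto $\pi_1(\Omega^*)$ as well.
\end{proof}

\section{Generating tuples and subgroups}

We can now prove the results announced in the introduction.

\subsection{Generating tuples}

\begin{proof}[Proof of Theorem~\ref{T: main}]
The subgroup $K=G$ is compressed.
Let $r=\rk(G)$, and let $y$ be a lift to $F$ of a generating $r$-tuple $\bar y$ of $G$.
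Each element of $X$ is the product of an element of $\langle y\rangle$ and finitely many conjugates of relators or of their inverses.
So there is a finite set $R$ of conjugates of relators such that $y$ and $R$ generate $F$.

Let $\Gamma$ and $\Omega$ be given by Proposition~\ref{P: saturation}.
Then $H(\Omega)=F$, so $\Omega$ is the rose with $m$ petals.
In the rose, the number of times that a cycle labelled $a^{n_a}$ crosses a given edge is a multiple of $n_a$, and $n_a\geq 100$.
Hence no non-empty family of relator cycles has a cut, and $\Gamma=\Omega$.
It follows that $r=m$ and that $[\Gamma]$ is the Nielsen class of $X$.
Both kinds of moves are reversible, so $\bar y$ is obtained from $X$ by Nielsen moves and power moves.

If the rose is marked, then a positive power of a period is primitive in $F$, and therefore some root is primitive.
So if no root is primitive, then $\bar y\in[\Gamma]$.
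\end{proof}

\begin{proof}[Proof of Corollary~\ref{C: lifting}]
An isomorphism $F/N'\to G$ sends $X$ to a generating $m$-tuple of $G$.
By Theorem~\ref{T: main}, this tuple is the image of a basis of $F$.
The automorphism of $F$ that sends $X$ to this basis induces the given isomorphism.
\end{proof}

\subsection{Subgroups of finite index}

\begin{proof}[Proof of Theorem~\ref{T: subgroups}\,(1)]
Suppose that some proper subgroup of finite index has rank at most $m$.
Choose such a subgroup $K$ with the least possible rank $r$, and let $j\geq 2$ be its index.
Since $\rk(G)=m$, the subgroup $K$ is compressed.

The preimage $\tilde K$ of $K$ in $F$ is free of rank $j(m-1)+1$.
Being finitely generated, it is generated by a lift $y$ of a generating $r$-tuple of $K$ together with a finite set $R$ of conjugates of relators.
Let $\Gamma$ and $\Omega$ be given by Proposition~\ref{P: saturation}, with $\Omega$ deduced from $\Gamma$ along $\cC$.
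Then $H(\Omega)=\tilde K$.
As a subgraph of the Schreier graph of $\tilde K\backslash F$, the graph $\Omega$ has at most $jm$ edges.
By Proposition~\ref{P: thin},
\[
100\ell|\cC|-jm\leq\exc(\cC)\leq 7\ell|\cC|,
\]
so $|\cC|\leq jm/93$.
Since $j\geq 2$ and $m\geq 2$, we get
\[
r=j(m-1)+1-|\cC|\geq 1+j\left(\frac{92m}{93}-1\right)\geq\frac{184m}{93}-1>m.
\]
This is a contradiction.
\end{proof}

\subsection{Compressed subgroups}

Let $K$ be a compressed subgroup of $G$, of rank $r$.

\begin{lem}
\label{L: presentation}
Let $\Omega$ be a saturated graph deduced from a carrier.
Then $\pi_1(\Omega^*)$ has a finite presentation on $r$ generators in which every relator is a proper power.
If $K$ is torsion-free, then $\pi_1(\Omega^*)$ is free of rank $r$.
\end{lem}

\begin{proof}
Let $\cC$ be the family along which $\Omega$ is deduced.
The group $\pi_1(\Omega_\cC)$ is free of rank $r$.
The group $\pi_1(\Omega^*)$ is its quotient by the finitely many relator cycles that do not lie on the line of a member of $\cC$.
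Let $C$ be such a cycle, labelled $a^{n_a}$.
The degree $d$ of its line divides $n_a$.

Suppose that $d=n_a$.
Then $\cC\cup\{C\}$ is simple, so it has a cut by Proposition~\ref{P: thin} and Lemma~\ref{L: flexible}.
This cut defines a graph whose fundamental group has rank $r-1$ and maps onto $K$, which is impossible.

Hence $d<n_a$, and $C$ is a proper power of a turn.
After discarding trivial relators, we obtain the required presentation.
Moreover, the turn represents an element of $K$ that is conjugate in $G$ to $a^d$.
This element has finite order, and it is non-trivial by Lemma~\ref{L: order}.
So if $K$ is torsion-free, there is no such cycle $C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T: subgroups}\,(2) and (3)]
Let $y$ be a lift to $F$ of a generating $r$-tuple of $K$.
Let $\varphi\colon F_r\to K$ be the corresponding epimorphism from the free group of rank $r$, and let $W$ be a finite subset of $\ker\varphi$.
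Choose a finite set $R$ of conjugates of relators such that $w(y)\in\langle R\rangle$ for all $w\in W$.
By Proposition~\ref{P: saturation}, $\varphi$ factors as a composition of epimorphisms
\[
F_r\longrightarrow\pi_1(\Omega^*)\longrightarrow K,
\]
the first of which kills $W$.

If $K$ is finitely presented, we can choose $W$ so that it normally generates $\ker\varphi$.
Then $\pi_1(\Omega^*)\cong K$, and (2) follows from Lemma~\ref{L: presentation}.

If $K$ is torsion-free, then $\pi_1(\Omega^*)$ is free of rank $r$ by the same lemma.
So the first epimorphism is an isomorphism, and $W\subset\{1\}$.
Since $W$ was arbitrary, $\varphi$ is injective.
This proves (3).
\end{proof}

\end{document}
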